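\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\newcommand{\dimmc}{\dim_{\mathrm{mc}}}

\begin{document}

\title{Small two-spheres and macroscopic dimension in positive scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

By the Gauss-Bonnet theorem, every metric $g$ of positive scalar curvature $R$ on the two-sphere satisfies
\[\area(S^2,g) \, \inf_{S^2} R \leq 8\pi,\]
and only the round metrics attain this bound.

Now let $(M,g)$ be a closed connected manifold of dimension $n \geq 3$ with positive scalar curvature, and put
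\[\mathscr{A}(M,g) = \inf \{\area(S^2,f^*g) \mid f: S^2 \to M \text{ is smooth and not null-homotopic}\},\]
so that $\mathscr{A}(M,g)=\infty$ if $\pi_2(M)=0$. For $n=3$ and $\pi_2(M) \neq 0$, Bray, Brendle, and Neves \cite{BBN} proved that $\mathscr{A}(M,g) \inf_M R \leq 8\pi$, with equality only for quotients of a round cylinder (see also \cite{Xu}). In higher dimensions the condition $\pi_2(M) \neq 0$ is not sufficient, as one sees by enlarging the first factor of $S^2 \times S^3$. Zhu \cite{Zhu} recovered the inequality and its rigidity when $n \leq 7$ and $M$ maps with non-zero degree to $S^2 \times T^{n-2}$. Related area estimates appear in \cite{Gromov-Zhu}, \cite{Richard}, and \cite{Wang-Xie}, and bounds for the stable $2$-systole in \cite{CHZ} and \cite{Stryker}.

We show here that it is enough to know the large-scale dimension of a covering space of $M$. The \emph{macroscopic dimension} $\dimmc X$ of a complete Riemannian manifold $X$ is the least $k$ such that $X$ admits a proper continuous map to a locally finite $k$-dimensional polyhedron with fibers of uniformly bounded diameter. Gromov \cite{Gromov96} conjectured that uniformly positive scalar curvature forces $\dimmc X \leq \dim X-2$, and this was recently proved in \cite{OpenAI-width}. Our subject is the borderline case. Let $n'=\max\{n,7\}$. We call $M$ \emph{large in codimension two} if some connected orientable covering space $X$ of $M$ satisfies
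\[\dimmc (X \times \mathbb{R}^{n'-n}) \geq n'-2.\]
This condition does not depend on $g$. For $n \geq 7$ it simply says that $\dimmc X \geq n-2$. In lower dimensions, the Euclidean factor makes room for a general position argument. Our main result is the following.

\begin{theorem}
\label{main}
Let $(M,g)$ be a closed connected manifold of dimension $n \geq 3$ with positive scalar curvature. If $M$ is large in codimension two, then $\pi_2(M) \neq 0$ and
\begin{equation}
\label{bound}
\mathscr{A}(M,g) \, \inf_M R \leq 8\pi.
\end{equation}
Equality occurs exactly when the universal cover of $(M,g)$ is the product of a round two-sphere with $\mathbb{R}^{n-2}$.
\end{theorem}

There is no spin assumption and no upper bound on $n$. If $n=3$ and $\pi_2(M) \neq 0$, the universal cover $\tilde M$ contains a ray, so $\tilde M \times \mathbb{R}^4$ contains a five-dimensional half-space. Thus Theorem \ref{main} includes the theorem of \cite{BBN}. It also extends Zhu's theorem from tori to all aspherical manifolds.

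\begin{corollary}
\label{aspherical}
The conclusions of Theorem \ref{main} hold if $M$ is orientable and there is a map from $M$ to a closed orientable aspherical manifold $N$ of dimension $n-2$ which is non-zero on $H^{n-2}(N;\mathbb{Z})$. In particular, they hold if $M$ maps with non-zero degree to $S^2 \times N$.
\end{corollary}

Read in the opposite direction, Theorem \ref{main} improves Gromov's bound by one dimension.

\begin{corollary}
\label{codim.three}
Let $(M,g)$ be a closed connected manifold of dimension $n \geq 7$ with positive scalar curvature. If $\pi_2(M)=0$, or more generally if $\mathscr{A}(M,g) \inf_M R > 8\pi$, then $\dimmc \tilde M \leq n-3$.
\end{corollary}

The examples $S^2 \times T^{n-2}$ and $S^3 \times T^{n-3}$ show that neither $8\pi$ nor $n-3$ can be lowered. The closest earlier result is due to Chodosh, Li, and Liokumovich \cite{CLL}, who proved $\dimmc \tilde M \leq 1$ when $n=4$ and $\pi_2(M)=0$, and when $n=5$ and $\pi_2(M)=\pi_3(M)=0$.

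Let us outline the proof. We map a covering space $X$ into a cube complex of large dimension, with bounded fibers. The local stretching theorem of \cite{OpenAI-width} allows us to enlarge the metric until this map varies very slowly, at a small cost in the spectral lower bound for scalar curvature. We then push the map off the cubes, one dimension at a time. To clear the center of a cube, we insert a long neck $\Sigma \times [-T,T]$ along a hypersurface of prescribed mean curvature, treat $\Sigma$ by induction, and spread the resulting deformation of $\Sigma$ along the neck. The process stops at the $(n-2)$-skeleton, where the centers of the cubes have preimages consisting of spheres of area at most $8\pi/\inf_M R$, up to an arbitrarily small error. If all these spheres are null-homotopic, they can be removed, and the map descends to the $(n-3)$-skeleton. In the case of equality, a perturbation argument gives $\Ric \geq 0$, and the splitting theorem applies.

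The stretching theorem, quoted as Theorem \ref{stretching} below, is the only result that we import from the preprint \cite{OpenAI-width}. That paper also cuts along walls, inserts cylinders, and uses Hardy inequalities to keep singular sets away from the deep intersections of the walls. We borrow these ideas, but our induction by paths of metrics needs no compatible system of walls. Slicing goes back to Schoen and Yau \cite{SY79}, its version with prescribed mean curvature to Gromov \cite{Gromov96}, and the use of graphs which degenerate to cylinders to \cite{SY81}. Spreading a path of metrics along a cylinder is a device of Gromov and Lawson \cite{Gromov-Lawson}. Our treatment of singular sets is also indebted to \cite{Brendle-Wang} and \cite{OpenAI-volume}.

\section{Inserting a neck}

In this section and the next, manifolds have no boundary, but they need not be complete or connected. For a Riemannian manifold $(X,g)$ and $\varphi \in C_c^\infty(X)$, let
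\[Q_g(\varphi) = \int_X (4 \, |d\varphi|_g^2 + R_g \, \varphi^2) \, d\mu_g.\]
We write $Q_g \geq P$ if $Q_g(\varphi) \geq \int_X P \varphi^2 \, d\mu_g$ for all such $\varphi$. Given a smooth positive measure $m = \rho \, d\mu_g$, we denote by $R_m(g) = R_g - 4\rho^{-1/2} \Delta_g \rho^{1/2}$ Perelman's weighted scalar curvature \cite{Perelman}. Integration by parts gives
\begin{equation}
\label{weight}
Q_g(\rho^{1/2}\psi) = \int_X (4 \, |d\psi|_g^2 + R_m(g) \, \psi^2) \, dm.
\end{equation}
In particular, $Q_g \geq R_m(g)$. Conversely, if $Q_g \geq P$ for a continuous function $P$, then for each $\eta>0$ there is a measure $m$ with $R_m(g) \geq P-\eta$. To see this, approximate $P$ from below by a smooth function $\tilde P$, and take for $\rho^{1/2}$ a positive supersolution of $-4\Delta+R-\tilde P$. The exhaustion argument of \cite{FCS}, which produces one, does not use completeness.

For a function $u$ on $X$, we put
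\[\hat g = g+du \otimes du, \quad v = (1+|du|_g^2)^{-1/2}, \quad Y = v \, \nabla u, \quad H = \Div_m Y.\]
Thus $\hat g$ is the metric on the graph of $u$ in $X \times \mathbb{R}$, the upward unit normal is $(-Y,v)$, and $H$ is the weighted mean curvature. Let $I\!I$ be the second fundamental form of the graph, and let $\mathscr{L} = \Delta_{\hat g} + \langle d\log\rho, d\,\cdot\,\rangle_{\hat g}$. The next lemma is a weighted form of an identity in \cite{SY81}; see also \cite{OpenAI-volume}.

\begin{lemma}
\label{graph}
Let $u$ be smooth, and let $\Ric_m = \Ric_g - D^2\log\rho$. Then $\mathscr{L}u = vH$ and
\begin{gather}
\mathscr{L}v = -\big(|I\!I|^2+\Ric_m(Y,Y)+Y(H)\big) \, v, \label{jacobi} \\
R_m(\hat g) = R_m(g)+H^2+2 \, Y(H)+|I\!I|^2+|d\log v|_{\hat g}^2. \label{identity}
\end{gather}
\end{lemma}

\textbf{Proof.}
The first equation is the formula for the Laplacian of the height function, and \eqref{jacobi} is the Jacobi equation for vertical translations. For $\hat m = \rho \, d\mu_{\hat g}$, the Gauss equations give
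\[R_{\hat m}(\hat g) = R_m(g)-2\Ric_m(Y,Y)+H^2-|I\!I|^2.\]
Since $m = v \, \hat m$, we have $R_m(\hat g) = R_{\hat m}(\hat g)-2v^{-1}\mathscr{L}v+|d\log v|_{\hat g}^2$. Substituting \eqref{jacobi} yields \eqref{identity}. \\

\begin{proposition}
\label{neck}
Let $(X,g)$ have dimension $d \geq 1$, and suppose that $Q_g \geq P$, where $P$ is continuous. Let $E_+$ and $E_-$ be disjoint closed sets such that $G = X \setminus (E_+ \cup E_-)$ is relatively compact. Let $h$ be locally Lipschitz and $q \geq 0$ continuous, with $2|dh| \leq h^2+q$. Assume that
\begin{equation}
\label{barrier}
\text{for each $x \in \partial E_\pm$ there is $r>0$ with $\pm h>2/r$ on $\overline{B}(x,2r)$.}
\end{equation}
Then, given $\eta>0$, there are smooth functions $\rho>0$ and $u_1,u_2,\dots$ on $X$ such that the following statements hold, where $\hat g_j = g+du_j \otimes du_j$.
\begin{itemize}
\item[(i)] The function $u_j$ is constant on $E_\pm$, and $\pm u_j>j$ there.
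\item[(ii)] There is a smooth path from $g$ to $\hat g_j$ of metrics $g' \geq g$ which agree with $g$ outside $G$ and satisfy $Q_{g'} \geq P-q-\eta$.
\item[(iii)] For all $\psi \in C_c^\infty(X)$, we have
\[Q_{\hat g_j}(\rho^{1/2}\psi) \geq \int_X \Big( \frac{3}{2} \, |d\psi|_{\hat g_j}^2+(P-q-\eta) \, \psi^2 \Big) \, \rho \, d\mu_{\hat g_j}.\]
\item[(iv)] Over $\{|u_j| \leq j\}$, the mean curvature of the graph of $u_j$ is bounded independently of $j$. The graphs converge locally in the Hausdorff sense to $(\Sigma \cup S) \times \mathbb{R}$, where $\Sigma \cup S$ is a compact subset of $G$. Here $\Sigma$ is a smooth hypersurface, and $S$ is a compact set disjoint from $\Sigma$ of Hausdorff dimension at most $d-8$, empty if $d \leq 7$. Along $\Sigma \times \mathbb{R}$ the convergence is smooth and has multiplicity one.
\end{itemize}
\end{proposition}

\textbf{Proof.}
\textit{Step 1: Preparation.} Choose $m=\rho \, d\mu_g$ with $R_m(g) \geq P-\eta/3$. Let $\Omega$ be a smooth compact domain containing $\overline{G}$ in its interior, and extend $g$ and $m$ smoothly from $\Omega$ to its double $\hat X$.

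Cover $\partial E_+$ by finitely many balls $B(x,r)$ as in \eqref{barrier}. On each $B(x,2r)$, replace $h$ by $\max\{h,2/(\dist(x,\cdot)-r)_+\}$, and put $h=\infty$ on $E_+$. Treat $E_-$ in the same way with opposite signs, and truncate the result at $\pm h_0$, where $h_0$ is a large constant. These operations preserve the inequality $2|dh| \leq h^2+q$. After mollifying, $h$ is smooth, $|h| \leq h_0$, and
\begin{equation}
\label{h}
2|dh| \leq h^2+q+\eta/3.
\end{equation}
Moreover, $h=\pm h_0$ on a neighborhood of $E_\pm$ which does not depend on $h_0$. We extend $h|_\Omega$ to $\hat X$ by reflection. Choose $r_0$, smaller than the injectivity radius of $\hat X$, such that $h=\pm h_0$ within distance $2r_0$ of $E_\pm \cap \Omega$. Then fix $h_0$ so large that $|\Div_m \nabla \dist(x,\cdot)^2| \leq 2r_0(h_0-1)$ on $B(x,r_0)$ for every $x \in \hat X$.

\textit{Step 2: An obstacle problem.} For $L \geq 0$ and $l \geq 1$, consider on $\hat X$ the equation
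\begin{equation}
\label{pde}
H = \beta(u)-h, \qquad \beta(z) = e^{l(z-L)}-e^{-l(z+L)}.
\end{equation}
The maximum principle gives $|\beta(u)| \leq h_0$. Hence $|H| \leq 2h_0$ and $|u| \leq L+l^{-1}\log(1+h_0)$. Since $\beta'>0$, we have $Y(H) \geq -|dh|$, so \eqref{jacobi} gives $\mathscr{L}v \leq Cv$. For a constant $A>0$, at a minimum point of $\log v-Au$ we find
\[0 \leq \mathscr{L}(\log v-Au) \leq C-A^2(1-v^2)+2h_0A.\]
If $A$ is large, then $v \geq \frac12$ at this point. This bounds $|du|$ everywhere, uniformly for $l \geq 1$ and bounded $L$. The same estimates hold with $th$ in place of $h$ for $0 \leq t \leq 1$, and the linearization is invertible because $\beta'>0$. By standard elliptic theory \cite{GT}, equation \eqref{pde} has a smooth solution, and the solutions are bounded in $W^{2,p}$, uniformly for $l \geq 1$ and bounded $L$. Here we fix $p>d+2$.

Let $u_L$ be a subsequential limit as $l \to \infty$. On $\{|u_L|<L\}$ it is smooth and satisfies $H=-h$. On $\{|u_L|=L\}$ we have $Y=0$, and therefore $H=0$ almost everywhere. The solution of \eqref{pde} minimizes $\int (v^{-1}-hu+l^{-2}\beta'(u)) \, dm$. Hence $u_L$ minimizes $\int (v^{-1}-hu) \, dm$ among Lipschitz functions with $|u| \leq L$. By strict convexity, this property determines $du_L$.

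We claim that $u_L(x)=\pm L$ if $x$ is within distance $r_0$ of $E_\pm \cap \Omega$. By symmetry we consider $E_+$. The function $\underline{u} = L-r_0+(r_0^2-\dist(x,\cdot)^2)^{1/2}$ has weighted mean curvature at least $1-h_0$ on $B(x,r_0)$, and infinite slope at the boundary. If $u$ solves \eqref{pde}, then $\underline{u}-u$ attains its maximum in the interior. At that point $\beta(u) \geq 1$, so $u \geq L \geq \underline{u}$. Thus $u(x) \geq \underline{u}(x)=L$, which proves the claim. We now restrict $u_L$ to $\Omega$ and extend it to $X$ by $\pm L$ on $E_\pm$.

\textit{Step 3: The curvature estimate.} By \eqref{weight}, \eqref{identity}, and integration by parts, every smooth $u$ satisfies
\begin{equation}
\label{integrated}
Q_{\hat g}((\rho v)^{1/2}\psi) \geq \int_X \big(4|d\psi|_{\hat g}^2+(R_m(g)+|d\log v|_{\hat g}^2) \, \psi^2\big) \, dm-\mathscr{B}_u(\psi),
\end{equation}
where $\mathscr{B}_u(\psi) = \int_X (H^2\psi^2+2H \, Y(\psi^2)) \, dm$. For $u=u_L$, we have $HY=-hY$ and $H^2=-hH$ almost everywhere. Using \eqref{h}, we obtain
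\[\mathscr{B}_{u_L}(\psi) = \int_{\{|u_L|<L\}} (2 \, Y(h)-h^2) \, \psi^2 \, dm \leq \int_X (q+\eta/3) \, \psi^2 \, dm.\]
Suppose that $u$ is smooth, that $du$ is supported in $G$, and that $du$ is sufficiently close to $du_L$ in $W^{1,p}$. The H\"older and Sobolev inequalities on $\Omega$ then give
\[\mathscr{B}_u(\psi) \leq \int_X \big(|d\psi|_{\hat g}^2+(q+2\eta/3) \, \psi^2\big) \, dm.\]
We insert this in \eqref{integrated} and use $3|d\psi|^2+\psi^2|d\log v|^2 \geq \frac32 v^{-1}|d(v^{1/2}\psi)|^2$. It follows that $\hat g$ satisfies the inequality in (iii).

Next, $du_L$ depends continuously on $L$ in $W^{1,p}$. Indeed, on $\hat X$ it is continuous in $C^0$ by compactness and uniqueness, so $H$ is weakly continuous in $L^2$. As $\int H^2 \, dm = -\int hH \, dm$ and $|H| \leq h_0$, the function $H$ is strongly continuous in $L^p$, and the elliptic $W^{2,p}$ estimate applies. We may therefore approximate the path $du_{L'}$, $0 \leq L' \leq L$, by a smooth path of smooth exact forms which are supported in $G$, starting at $0$, such that the inequality in (iii) holds along the path. We can arrange that the path ends at $d\tilde u_L$, where $|\tilde u_L-u_L|<1$ everywhere and $\tilde u_L=u_L$ on $\{|u_L| \leq L-1\} \cup E_+ \cup E_-$.

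\textit{Step 4: The limit.} For a solution of \eqref{pde}, the unit vector field $(-Y,v)$ on $\hat X \times \mathbb{R}$ has weighted divergence $h-\beta(u)$. Since $\beta$ is increasing, the divergence theorem shows that the subgraph $\{z<u\}$ minimizes weighted perimeter minus $\int (h-\beta(z)) \, dm \, dz$ under compactly supported changes. Therefore, the subgraph of $u_L$ minimizes weighted perimeter minus $\int h \, dm \, dz$ in $\hat X \times (-L,L)$.

We apply the compactness and regularity theory for such minimizers (see \cite{Maggi}, \cite{Morgan}). Along a sequence $L \to \infty$, the subgraphs converge to a minimizer in $\hat X \times \mathbb{R}$ which contains its own downward translates. These translates decrease to a minimizer of the form $E \times \mathbb{R}$. By a diagonal argument, there are numbers $L_j$ and $z_j$ with $L_j-|z_j| \geq j+3$ such that the subgraphs of $u_{L_j}-z_j$ converge to $E \times \mathbb{R}$. The boundaries converge locally in the Hausdorff sense, and smoothly with multiplicity one near regular points. The singular set of the limit is invariant under vertical translations and has dimension at most $d-7$. Let $\Sigma$ and $S$ be the regular and singular parts of $\partial E \cap \Omega$. By Step 2, they lie in $G$. The functions $u_j = \tilde u_{L_j}-z_j$ have the required properties. \\

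Near the singular set, the gradient term in (iii) can be traded for a large potential.

\begin{lemma}
\label{hardy}
In the situation of Proposition \ref{neck}, let $\Lambda>0$. There is a continuous function $w: X \to [1,\infty]$, infinite exactly on $S$ and smooth elsewhere, with the following properties.
\begin{itemize}
\item[(i)] For each $A>0$ and each point $x$ sufficiently close to $S$, there is $r>0$ such that $w>A(1+r^{-3})$ on $\overline{B}(x,2r)$.
\item[(ii)] For large $j$, we have
\[Q_{\hat g_j} \geq P-q-2\eta+1_{\{|u_j| \leq j/2\}} \Big(2\Lambda(1-w^{-1})+\frac14 \, |d\log w|_{\hat g_j}^2\Big).\]
\item[(iii)] The metric $\gamma$ induced by $g$ on $\Sigma$ satisfies
\[Q_\gamma \geq P-q-2\eta+2\Lambda(1-w^{-1})+\frac14 \, |d\log w|_\gamma^2.\]
\end{itemize}
\end{lemma}

\textbf{Proof.}
If $S$ is empty, take $w=1$. Otherwise $d \geq 8$. Embed $X$ isometrically in a Euclidean space, and let $\theta>0$ be small. For each $l \geq 1$, cover $S$ by finitely many open Euclidean balls with centers $x_{li} \in S$ and radii $r_{li}$ such that $\sum_i r_{li}^{d-15/2} \leq 2^{-l}\theta$. Define
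\[w(x) = 1+\sum_{l,i} r_{li}^{d-15/2} \, |x-x_{li}|^{4-d}.\]
This function is smooth outside $S$, and $w(x) \geq 3^{4-d} \, r_{li}^{-7/2}$ if $|x-x_{li}| \leq 3r_{li}$. This gives (i) and the continuity of $w$.

Let $\varrho = (|x-x_{li}|^2+c)^{1/2}$, where $c>0$. On the graph of $u_j$ over $\{|u_j| \leq j\}$, the mean curvature bound gives $\mathscr{L}\varrho^2 \geq 2(d-1)-C\varrho$. Since $|d\varrho| \leq 1$, we obtain
\[\mathscr{L}\varrho^{4-d} \leq -(d-4) \, \varrho^{2-d}+C\varrho^{3-d} \leq -4\Lambda \, \varrho^{4-d}+C',\]
where $C'$ is independent of $j$, $c$, and the center. Let $\tilde w$ be a finite partial sum of $w$, with each distance regularized in this way. Then
\[-\tilde w^{-1/2}\mathscr{L}\tilde w^{1/2} \geq 2\Lambda(1-\tilde w^{-1})+\frac14 \, |d\log \tilde w|_{\hat g_j}^2-C'\theta.\]
We choose $\theta$ so that $C'\theta \leq \eta/2$. Integration by parts and Fatou's lemma give
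\[\int |d\psi|_{\hat g_j}^2 \, \rho \, d\mu_{\hat g_j} \geq \int \Big(2\Lambda(1-w^{-1})+\frac14 \, |d\log w|_{\hat g_j}^2-\frac{\eta}{2}\Big) \, \psi^2 \, \rho \, d\mu_{\hat g_j}\]
for $\psi$ supported in $\{|u_j|<j\}$. We apply this to $\zeta\psi$, where $\psi$ is arbitrary and $\zeta$ is a cutoff function of $u_j$ which equals $1$ on $\{|u_j| \leq j/2\}$ and satisfies $|d\zeta|_{\hat g_j} \leq 3/j$. As $|d(\zeta\psi)|^2 \leq \frac32|d\psi|^2+27j^{-2}\psi^2$, statement (ii) follows from Proposition \ref{neck} (iii).

In both cases, letting $j \to \infty$ in (ii) gives the bound in (iii) for the product $\Sigma \times \mathbb{R}$. Test functions which vary slowly in the second factor give it for $\Sigma$. \\

\section{Deforming maps to Euclidean space}

We write $I_r = [-r,r]^k$ and $I_r' = [-r,r]^{k-1}$. The next result is the main step of the proof. We control $df$ through a term $|df|^4$ in the potential, rather than by a uniform bound, because our maps will be steep near singular sets.

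\begin{proposition}
\label{deformation}
Given an integer $k \geq 0$ and numbers $0<\sigma'<\sigma$ and $K'>0$, there is a constant $K$ with the following property. Let $(X,g)$ have dimension $d \leq k+2$, let $U \subset X$ be open, and let $f: U \to \mathbb{R}^k$ be a smooth map such that $Z=f^{-1}(I_1)$ is compact. Suppose that $Q_g \geq P$, where $P$ is continuous and $P \geq \sigma+K|df|_g^4$ on $Z$. Then, for each $\delta>0$, there is a smooth path $(g_t,f_t)$, $0 \leq t \leq 1$, starting at $(g,f)$, such that:
\begin{itemize}
\item[(i)] We have $g_t \geq g$ and $f_t(Z) \subset I_1$, and $(g_t,f_t)=(g,f)$ outside $Z$.
\item[(ii)] We have $Q_{g_t} \geq 1_Z \, (\sigma'+K'|df_t|_{g_t}^4)+1_{X \setminus Z} \, (P-\delta)$.
\item[(iii)] If $d<k+2$, the image of $f_1$ is disjoint from $I_{16^{-k}}$. If $d=k+2$, then $0$ is a regular value of $f_1$, and the metric induced by $g_1$ on the closed surface $f_1^{-1}(0)$ satisfies $Q \geq \sigma'$.
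\end{itemize}
\end{proposition}

\textbf{Proof.}
We use induction on $k$. If $k=0$ or $d=0$, then $Z$ is a union of closed components of $X$. For $d \leq 1$, the test function $1_Z$ shows that $Z$ is empty. Hence the constant path works in these cases.

Now assume $k,d \geq 1$, and write $f=(a,b)$, where $a$ is the first coordinate. Put $\varepsilon=(\sigma-\sigma')/10$ and $\eta=\min\{\delta,\varepsilon\}/10$. Let $K_2=8c^4K'$, where $c=c(k) \geq 1$ is the constant in Step 3. Let $K_0$ be the constant supplied by the induction hypothesis for the data $(k-1,\sigma-3\varepsilon,\sigma-2\varepsilon,K_2)$, and put $K_1=\max\{8^4K_0,K_2\}$. Paths will be made stationary near their endpoints before they are concatenated.

\textit{Step 1: The neck.} Fix a smooth function $\ell$ on $\mathbb{R}^k$ such that $\ell(y)=8y_1$ on $I_{1/2}$ and $\ell=-2$ outside $I_{3/4}$. Extend $\ell \circ f$ to $X$ by $-2$, and let $E_\pm=\{\pm \ell \circ f \geq 2\}$. The complement $G$ of these sets lies in $f^{-1}(I_{3/4})$. Inside $f^{-1}(I_{1/2})$, the set $E_\pm$ is given by $\pm a \geq \frac14$.

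Let $\theta: (-1,1) \to \mathbb{R}$ be the odd increasing diffeomorphism such that $\theta'$ is a constant multiple of $(1+\theta^2)^{3/4}$. By Young's inequality, the function $h=\varepsilon^{1/2} \, \theta(\ell \circ f)$ satisfies
\[2|dh| \leq h^2+\varepsilon+C_0|df|_g^4, \qquad C_0=C_0(k,\varepsilon).\]
Set $h=\pm\infty$ where $\pm \ell \circ f \geq 1$, and truncate $h$ at a level so high that \eqref{barrier} holds. Let $q$ be the product of $\varepsilon+C_0|df|_g^4$ with a cutoff function which equals $1$ on $f^{-1}(I_{3/4})$ and vanishes outside $Z$. We take $K=K_1+C_0$, so that
\begin{equation}
\label{reserve}
P-q \geq \sigma-\varepsilon+K_1|df|_g^4 \quad \text{on } Z.
\end{equation}
Proposition \ref{neck} now provides $u_j$, $\hat g_j$, $\Sigma$, and $S$. Let $O$ be the preimage under $f$ of the interior of $I_{1/3}$, and let $U'=\Sigma \cap O$. Note that $\overline{G} \cap O \cap b^{-1}(I_{1/4}')$ is a compact subset of $O$.

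If $S \neq \emptyset$, the compact set $b(S)$ has dimension at most $d-8<k-1$. By expanding a small ball which it misses, we obtain a diffeomorphism $\Psi$ of $\mathbb{R}^{k-1}$ which is the identity outside $I_{1/4}'$ and satisfies $\Psi(b(S)) \cap I_{1/8}'=\emptyset$. If $S=\emptyset$, let $\Psi$ be the identity. Let $C_1$ be a constant, depending only on $k$, $\Psi$, and $\sup_Z |df|_g$, which is large enough for the two gradient bounds in which it appears below. We apply Lemma \ref{hardy} with $\Lambda=K_1C_1^4$ to obtain $w$.

\textit{Step 2: Deforming the cross-section.} Suppose first that $S \neq \emptyset$. On $(\Sigma,\gamma)$, the function $h'=\eta^{1/2}\sinh(\frac13\log(w/w_0))$ satisfies
\[2|dh'| \leq h'^2+\eta+\frac19 \, |d\log w|_\gamma^2.\]
We choose the constant $w_0$ so large that \eqref{barrier} holds for $h'$ and $E_-'=\Sigma \cap \{w \leq 2\}$. By Lemma \ref{hardy} (i), it also holds for $E_+'=\Sigma \cap \{w \geq w_1\}$ if $w_1$ is large enough. We may thus apply Proposition \ref{neck} to $\Sigma$. In view of \eqref{reserve} and Lemma \ref{hardy} (iii), this gives a compactly supported path of metrics $\geq \gamma$, from $\gamma$ to a metric $\gamma'$, along which
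\[Q \geq P' := \sigma-2\varepsilon+K_1|df|_g^4+2\Lambda(1-w^{-1})+\frac18 \, |d\log w|_\gamma^2.\]
By composing the height function of the graph with a cutoff function, we also obtain a smooth function $\chi: \Sigma \to [0,1]$ with $\chi=0$ on $E_-'$, $\chi=1$ on $E_+'$, and $|d\chi|_{\gamma'} \leq 1$. If $S=\emptyset$, we take $\gamma'=\gamma$ and $\chi=0$, and define $P'$ in the same way.

Keeping the metric $\gamma'$ fixed, we deform $b|_{U'}$ linearly to
\[b' = b+\chi \, (\Psi(b)-b).\]
The differentials of the intermediate maps are bounded by $|df|_g$ where $w \leq 2$, and by $C_1$ elsewhere. In particular, $P' \geq \sigma-2\varepsilon+K_1|db'|_{\gamma'}^4$ on $U'$, and likewise for the intermediate maps. The set $b'^{-1}(I_{1/8}')$ is contained in $b^{-1}(I_{1/4}')$ and stays away from $S$, so it is a compact subset of $U'$. Hence the induction hypothesis applies to $(\Sigma,\gamma')$, the potential $P'$, and the map $8b': U' \to \mathbb{R}^{k-1}$, with $\varepsilon$ in place of $\delta$.

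We concatenate these three deformations to a path $(\gamma_s,b_s)$, $0 \leq s \leq 1$, which starts at $(\gamma,b)$. Then $\gamma_s \geq \gamma$, and $b_s=b$ outside $b^{-1}(I_{1/4}')$. The pair $(\gamma_1,8b_1)$ satisfies (iii) with $(d-1,k-1)$ in place of $(d,k)$. Fix $w_2 \geq 2$ so large that $\Psi(b) \notin I_{1/8}'$ on $Z \cap \{w>w_2\}$, and
\[\gamma_s=\gamma, \qquad b_s=b+\kappa(s) \, (\Psi(b)-b) \qquad \text{where } w>w_2.\]
Here $\kappa: [0,1] \to [0,1]$ is smooth, $\kappa(0)=0$, and $\kappa(1)=1$. Let $e_s=|db_s|_{\gamma_s}$ on $U'$ and $e_s=|df|_g$ on $\Sigma \setminus U'$. After increasing $w_2$ if necessary, we have
\begin{equation}
\label{slice}
Q_{\gamma_s} \geq \sigma-3\varepsilon+K_2 \, e_s^4+\frac18 \, 1_{\{w>w_2\}} \, |d\log w|_\gamma^2.
\end{equation}

\textit{Step 3: The first coordinate.} From now on, $T$ is a large number, and $j$ is large depending on $T$. Fix a cutoff function $\zeta$ which equals $1$ on $I_{1/3}$ and vanishes outside $I_{1/2}$. Fix a smooth odd nondecreasing function $\Theta$ with $\Theta(z)=z/8$ for $|z| \leq 1$ and $\Theta(z)=\frac14$ for $z \geq 3$. Define
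\[\bar a(x,z) = (1-\zeta(f(x))) \, a(x)+\zeta(f(x)) \, \Theta(z/T), \qquad a_j(x)=\bar a(x,u_j(x)).\]
We first deform $g$ to $\hat g_j$ by Proposition \ref{neck} (ii), and then deform $f$ linearly to $(a_j,b)$. Since $|du_j|_{\hat g_j} \leq 1$, the differentials of these maps are bounded by $c \, (|df|_g+1/T)$ for a constant $c=c(k)$. By \eqref{reserve}, both deformations satisfy (i) and (ii). It remains to continue the path from $(\hat g_j,(a_j,b))$. We use the notation $(g_t,f_t)$ for this last part.

\textit{Step 4: The other coordinates.} Let $\tau(z)=\tau_0(z/T)$, where $\tau_0$ is a fixed cutoff function which equals $1$ on $[-1,1]$ and is supported in $(-2,2)$. On $\Sigma \times \mathbb{R}$, we consider
\[\bar g_t = \gamma_{t\tau(z)}+dz^2, \qquad \bar f_t=(\bar a,b_{t\tau(z)}),\]
where $b_s$ is extended by $b$ outside $U'$. The scalar curvature of $\bar g_t$ differs from that of $\gamma_{t\tau(z)}$ by $O(T^{-2})$, and $\partial_z \bar f_t=O(T^{-1})$. Integrating \eqref{slice} over $z$, we conclude that
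\begin{equation}
\label{model}
Q_{\bar g_t} \geq \sigma-4\varepsilon+K'|d\bar f_t|_{\bar g_t}^4+\frac18 \, 1_{\{w>w_2\}} \, |d\log w|_\gamma^2.
\end{equation}

We transfer this deformation to $X$. Let $w_3$ be a constant much larger than $w_2$. For large $j$, we write the graph of $u_j$ as a normal graph over $\Sigma \times \mathbb{R}$. This gives embeddings
\[\Phi_j: (\Sigma \cap \{w<w_3\}) \times (-4T,4T) \to X\]
with $u_j \circ \Phi_j=z$. They converge smoothly to the projection onto $\Sigma$, and $\Phi_j^*\hat g_j \to \bar g_0$. By Proposition \ref{neck} (iv), the image of $\Phi_j$ contains $\{w \leq w_3/2, \ |u_j| \leq 3T\}$. The map
\[\xi_t = b_{t\tau(z)}-b-\kappa(t\tau(z)) \, (\Psi(b)-b)\]
has compact support in $U' \times (-2T,2T)$ and vanishes where $w>w_2$. We define
\[g_t = \hat g_j+(\Phi_j)_*(\bar g_t-\bar g_0).\]
Outside $O$ we put $f_t=(a_j,b)$, and on $O$ we put
\[f_t = \big(a_j, \ b+\kappa(t\tau(u_j)) \, (\Psi(b)-b)+\xi_t \circ \Phi_j^{-1}\big).\]
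The terms involving $\Phi_j$ are extended by zero. Both corrections to $b$ have compact support in $O$, so $f_t$ is smooth, and (i) holds. Moreover, $\Phi_j^*(g_t,f_t) \to (\bar g_t,\bar f_t)$ smoothly, uniformly in $t$.

To prove (ii), we choose a smooth function $\vartheta: X \to [0,\pi/2]$ which is a product of a function of $\log w$ and a function of $u_j/T$. We require that $\vartheta=\pi/2$ on $\{w \leq w_2+1, \ |u_j| \leq 2T\}$ and $\vartheta=0$ outside $\{w \leq w_3/2, \ |u_j| \leq 3T\}$. If $w_3$ and $T$ are large, we can arrange that
\[4|d\vartheta|_{g_t}^2 \leq 1_{\{|u_j| \leq 3T\}} \Big(\varepsilon+\frac{1}{10} \, 1_{\{w \geq w_2+1\}} \, |d\log w|_{\hat g_j}^2\Big).\]
For every test function $\varphi$, we have
\[Q_{g_t}(\varphi) = Q_{g_t}(\varphi\sin\vartheta)+Q_{g_t}(\varphi\cos\vartheta)-4\int_X |d\vartheta|_{g_t}^2 \, \varphi^2 \, d\mu_{g_t}.\]
Let $P_t$ denote the potential in (ii). It suffices to establish the lower bound $P_t+4|d\vartheta|^2$ for each of the two test functions on the right. For $\varphi\sin\vartheta$, this follows from \eqref{model} and smooth convergence, since $\sigma'=\sigma-10\varepsilon$. On the support of $\varphi\cos\vartheta$, we have $g_t=\hat g_j$, and each point of $Z$ in this support is of one of two types:
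\begin{itemize}
\item We have $|u_j| \geq 2T$. Then $K'|df_t|^4 \leq K_2|df|_g^4+\varepsilon$ by Step 3.
\item We have $|u_j|<2T$ and $w \geq w_2+1$. Then the term $\xi_t$ vanishes nearby, so $|df_t| \leq C_1$ and $K'|df_t|^4 \leq 2\Lambda(1-w^{-1})$.
\end{itemize}
Outside $Z$, both $q$ and $d\vartheta$ vanish. Hence the required bound follows from \eqref{reserve} and Lemma \ref{hardy} (ii).

Finally, we check (iii). Suppose that $f_1(x) \in I_{1/8}$. If $x \notin O$, then $|a(x)| \geq \frac13$, and the description of $E_\pm$ in Step 1 gives $|a_j(x)| \geq \frac14$, which is impossible. So $x \in O$, and therefore $|u_j(x)| \leq T$. If $w(x) \geq w_2+1$, the second component of $f_1(x)$ would be $\Psi(b(x)) \notin I_{1/8}'$. Thus $x$ lies in the image under $\Phi_j$ of a fixed compact subset of $U' \times [-T,T]$. On this set, $f_1 \circ \Phi_j$ converges smoothly to $(z/(8T),b_1)$, and $\Phi_j^*g_1$ converges smoothly to $\gamma_1+dz^2$. For large $j$, statement (iii) follows from the corresponding property of $(\gamma_1,8b_1)$. \\

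\section{Proof of (\ref{bound})}

Let $\lambda(g)$ be the lowest eigenvalue of $-4\Delta+R$ on the closed manifold $(M,g)$, so that $\lambda(g) \geq \inf_M R$. In this section we assume only that $\lambda(g)>0$. We use the following result, in which $\mathscr{D}(g,t)$ stands for $R_m(g)$ with $m=e^{-t} \, d\mu_g$.

\begin{theorem}[\cite{OpenAI-width}, Theorem 3.1]
\label{stretching}
Given $n \geq 2$ and $0<\delta<\frac{1}{10}$, there are constants $W,T \geq 1$ with the following property. Let $g_0 \leq g_1$ be complete smooth metrics on an $n$-manifold without boundary, and let $t_1 \geq T$ be smooth. Let $A$ be a nonempty compact set and $B$ a nonempty closed set with $\dist_{g_0}(A,B) \geq W$, and let $0<\delta'<\delta$. Then there are smooth $g_2 \geq g_1$ and $t_2 \geq t_1$, which differ from $g_1$ and $t_1$ only on a compact subset of $\{\dist_{g_0}(A,\cdot)<W\}$, such that $\dist_{g_2}(A,B) \geq 1.004 \, W$ and
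\[\mathscr{D}(g_2,t_2) \geq \mathscr{D}(g_1,t_1)+t_2^2-t_1^2-\delta \, (\tr_{g_1} g_0-\tr_{g_2} g_0) \, t_2^2-\delta' \, t_2^2.\]
\end{theorem}

Let $X$ be a connected noncompact covering space of $M$, with the lifted metric $g$. Given $D>0$, we choose a maximal $D$-separated set $\{x_i: i \in \mathbb{N}\}$ in $X$, and put $A_i=\overline{B}(x_i,D)$ and $B_i=X \setminus B(x_i,2D)$. The sets $A_i$ cover $X$. The next lemma is the iteration used in \cite{OpenAI-width}.

\begin{lemma}
\label{far}
For each $\sigma<\lambda(g)$ there is $D>0$ such that, for every $L$, some metric $g' \geq g$ on $X$ satisfies $Q_{g'} \geq \sigma$ and $\dist_{g'}(A_i,B_i) \geq L$ for all $i$.
\end{lemma}

\textbf{Proof.}
Choose $\delta$ so that $1-(n+1)\delta = 1.004^{-2}$. Suppose that $g_0 \geq g$, $t_0 \geq T$, and $\dist_{g_0}(A_i,B_i) \geq sW$ for all $i$. After multiplying the metrics by $s^{-2}$, we apply Theorem \ref{stretching} to the pairs $(A_i,B_i)$ in turn, with the same background $g_0$ and with $\delta'=2^{-i}\delta$. The changes are locally finite, and the trace terms telescope. Scaling back, we obtain a pair $(g',t')$ such that $\dist_{g'}(A_i,B_i) \geq 1.004 \, sW$ and
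\[\mathscr{D}(g',t')-(1.004 \, s)^{-2} \, t'^2 \geq \mathscr{D}(g_0,t_0)-s^{-2} \, t_0^2.\]
The first eigenfunction on $M$ gives a bounded function $t \geq T$ on $X$ with $\mathscr{D}(g,t)=\lambda(g)$. Choose $s$ so that $s^{-2}t^2 \leq \lambda(g)-\sigma$, put $D=sW$, and repeat the construction finitely many times. \\

We consider smooth maps $F=(F_i): X \to [0,1]^{\mathbb{N}}$ such that
\begin{equation}
\label{labels}
F_i=1 \text{ on } A_i, \qquad F_i=0 \text{ on } B_i.
\end{equation}
The $k$-skeleton of the cube $[0,1]^{\mathbb{N}}$ consists of the points with at most $k$ coordinates in $(0,1)$. Condition \eqref{labels} is preserved if we move each point $F(x)$ within the smallest closed face which contains it.

\begin{proposition}
\label{spheres}
Suppose that $X$ is orientable and $0<\sigma<\lambda(g)$. For some $D$, there is a smooth map $F$ into the $(n-2)$-skeleton which satisfies \eqref{labels}, such that the center of each $(n-2)$-face is a regular value. Every component of the preimage of a center is a two-sphere, whose area is at most $8\pi/\sigma$ and whose intrinsic diameter is bounded in terms of $\sigma$.
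\end{proposition}

\textbf{Proof.}
Take $D$ from Lemma \ref{far} for some $\bar\sigma \in (\sigma,\lambda(g))$. Since $M$ is closed, the cover of $X$ by the balls $B(x_i,2D)$ has multiplicity at most $k_0$ for some $k_0 \geq n$. Fix numbers $\sigma=\sigma_{n-3}<\dots<\sigma_{k_0}<\bar\sigma$. For $n-2 \leq k \leq k_0$, we claim that the following holds: for every $K$, there are a metric $g' \geq g$ and a smooth map $F$ into the $k$-skeleton which satisfy \eqref{labels} and
\[Q_{g'} \geq \sigma_k+K|dF|_{g'}^4.\]
For $k=k_0$, this follows from Lemma \ref{far}, since we can choose $|dF_i|_{g'} \leq 2/L$.

Assume the claim for $k$. Let $K'$ be given, and take $K$ sufficiently large. The preimages $U$ of the open $k$-faces form a locally finite family of disjoint, relatively compact open sets. On each $U$, exactly $k$ coordinates of $F$ lie in $(0,1)$, and the others are constant. We apply Proposition \ref{deformation} to these sets in turn, with $\sigma'=\sigma_{k-1}$, taking the corresponding functions $4F_i-2$ as the components of $f$. We choose the losses $\delta$ to have sum less than $(\sigma_k-\sigma_{k-1})/2$, so that the hypothesis holds at every stage with $(\sigma_k+\sigma_{k-1})/2$ in the role of $\sigma$. After each application, we make the potential continuous again by interpolating in $U \setminus Z$ between the two expressions in (ii), of which the first is the smaller. In the limit, we obtain a new pair $(g',F)$ with $Q_{g'} \geq \sigma_{k-1}+K'|dF|_{g'}^4$.

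If $k>n-2$, the new map avoids a cube of half-width $r=16^{-k}/4$ around the center of each $k$-face. We compose every coordinate with a fixed smooth map $[0,1] \to [0,1]$ which equals $0$ on $[0,\frac12-r]$ and $1$ on $[\frac12+r,1]$. The result maps into the $(k-1)$-skeleton, and $|dF|$ increases at most by a factor depending on $k$. As $K'$ was arbitrary, the claim holds for $k-1$.

For $k=n-2$, the centers are regular values of the new map, and each component $\Gamma$ of their preimages satisfies $Q \geq \sigma$ in the metric induced by $g'$. The test function $1$ gives
\[\sigma \, \area(\Gamma,g') \leq 4\pi\chi(\Gamma).\]
Since $\Gamma$ has trivial normal bundle, it is orientable, hence a sphere. If its diameter were too large, there would be a smooth function on $\Gamma$ with very small gradient which takes both values $\pm 2$. Proposition \ref{deformation} with $k=1$ and $d=2$ would deform it to a function which still takes these values but has no zero. This is impossible. As $g \leq g'$, both bounds hold for $g$. \\

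\begin{proposition}
\label{removal}
If $n \geq 7$ and $\mathscr{A}(M,g) \, \lambda(g)>8\pi$, then every connected orientable covering space $X$ of $M$ satisfies $\dimmc X \leq n-3$.
\end{proposition}

\textbf{Proof.}
We may assume that $X$ is noncompact. Choose $\sigma \in (0,\lambda(g))$ with $8\pi/\sigma<\mathscr{A}(M,g)$. Proposition \ref{spheres} gives a map $F$ and a locally finite family of spheres $\Gamma$, all of which are null-homotopic.

The null-homotopies can be chosen with uniformly bounded diameter. Indeed, by the bound on the intrinsic diameter, the projection of each $\Gamma$ to $M$ has a lift which lies in a fixed finite connected subcomplex of $\tilde M$. The inclusion of this subcomplex factors through a finite simply connected complex $V$, obtained by attaching $2$-cells. The kernel of $\pi_2(V) \to \pi_2(\tilde M)$ is finitely generated, so all its elements become trivial in one compact subset of $\tilde M$.

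Since $n \geq 7$, general position turns these null-homotopies into a locally finite family of disjoint embedded $3$-disks. We thicken them to disjoint closed $n$-balls $B_\Gamma$ of diameter at most $D'$, where $D'$ is independent of $\Gamma$. The sphere $\Gamma$ is unknotted in $B_\Gamma$. It has a tubular neighborhood $S^2 \times D^{n-2}$ in the interior of $B_\Gamma$ on which $F$ is the projection onto a small ball around the center of a face. Composing $F$ with the radial projections from the centers, we obtain a map $F'$ from the complement of the spheres to the $(n-3)$-skeleton. We will extend $F'|_{\partial B_\Gamma}$ over each $B_\Gamma$.

Let $J$ be the finite set of indices $i$ such that $B(x_i,2D)$ meets $B_\Gamma$. By \eqref{labels}, $F'$ maps $B_\Gamma \setminus \Gamma$ to the $(n-3)$-skeleton $C_\Gamma$ of the complex
\[\{y \in [0,1]^J: \max_{i \in J} y_i=1\}.\]
This complex is star-shaped about $(1,\dots,1)$. Therefore, $C_\Gamma$ is $(n-4)$-connected, and in particular $3$-connected.

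Let $W_\Gamma$ be obtained from $B_\Gamma$ by replacing $S^2 \times D^{n-2}$ with $D^3 \times S^{n-3}$. On $S^2 \times S^{n-3}$, the map $F'$ depends only on the second factor, so it extends to a map $W_\Gamma \to C_\Gamma$. As $\Gamma$ is unknotted and $\pi_2(SO(n-2))=0$, the manifold $W_\Gamma$ is $S^3 \times S^{n-3}$ with an open ball removed. It retracts to $S^3 \vee S^{n-3}$, and its boundary represents the Whitehead product of the two spheres. Since $\pi_3(C_\Gamma)=0$, this product maps to zero. Hence $F'|_{\partial B_\Gamma}$ extends to a map $B_\Gamma \to C_\Gamma$.

We have constructed a continuous map from $X$ to the $(n-3)$-skeleton. At each point $x$, some coordinate equals $1$, and the $i$-th coordinate vanishes unless $\dist(x,x_i) \leq 2D+D'$. Thus it is a proper map into a locally finite subcomplex, and its fibers have diameter at most $4D+2D'$. \\

Passing from $M$ to its product with a flat torus $T^{n'-n}$ changes neither $\mathscr{A}$ nor $\lambda$. If $M$ is large in codimension two, Proposition \ref{removal} therefore gives
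\begin{equation}
\label{spectral}
\mathscr{A}(M,g) \, \lambda(g) \leq 8\pi
\end{equation}
for every metric $g$ with $\lambda(g)>0$. This proves \eqref{bound} and shows that $\pi_2(M) \neq 0$. Corollary \ref{codim.three} is a special case of Proposition \ref{removal}. \\

\textbf{Proof of Corollary \ref{aspherical}.}
We may assume that the map $M \to N$ is smooth. By Poincar\'e duality, a regular fiber is non-zero in $H_2(M;\mathbb{Z})$. This fiber lifts to the pull-back of the universal cover $\tilde N$. Hence, for some component $X$ of the pull-back, the proper map $X \to \tilde N$ has a fiber which is non-zero in $H_2(X;\mathbb{Z})$. Taking products with $\mathbb{R}^{n'-n}$, we obtain a proper Lipschitz map $\phi: X' \to N'$ which is non-zero on $H_c^{n'-2}(N';\mathbb{Z})$.

Suppose that there is a proper map $p: X' \to V$ with uniformly bounded fibers, where $V$ is a locally finite polyhedron of dimension at most $n'-3$. After subdividing and passing to a subcomplex, we may assume that the preimages of the open stars of the vertices are nonempty and uniformly bounded. The space $N'$ is uniformly contractible, since it is the universal cover of a closed aspherical manifold. By induction over the skeleta, we find a proper map $\psi: V \to N'$ such that $\psi \circ p$ is at bounded distance from $\phi$, and hence properly homotopic to $\phi$. This contradicts $H_c^{n'-2}(V;\mathbb{Z})=0$. So $M$ is large in codimension two.

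\section{The case of equality}

Throughout this section, $M$ is large in codimension two, $g$ has positive scalar curvature, and
\[\mathscr{A}(M,g) \, \inf_M R = 8\pi.\]

\begin{proposition}
\label{ricci}
The metric $g$ has constant scalar curvature and nonnegative Ricci curvature.
\end{proposition}

\textbf{Proof.}
By \eqref{spectral}, we have $\lambda(g)=\inf_M R$. Consequently, both the first eigenfunction and $R$ are constant. Suppose that the Ricci tensor has a negative eigenvalue at some point. Then there is a smooth symmetric two-tensor $\alpha \geq 0$ with $\int_M \langle \Ric,\alpha \rangle \, d\mu_g<0$. The first variation formula for $\lambda$ (see \cite{Perelman}) gives
\[\frac{d}{dt}\lambda(g+t\alpha)\Big|_{t=0} = -\frac{1}{\mathrm{vol}(M,g)} \int_M \langle \Ric,\alpha \rangle \, d\mu_g>0.\]
On the other hand, $\mathscr{A}(M,g+t\alpha) \geq \mathscr{A}(M,g)$ for $t \geq 0$. For small $t>0$, the metric $g+t\alpha$ violates \eqref{spectral}. \\

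By the splitting theorem of Cheeger and Gromoll \cite{Cheeger-Gromoll}, the universal cover is a Riemannian product $M_0 \times \mathbb{R}^l$, where $M_0$ is compact and simply connected. The deck group preserves the splitting and acts properly on $\mathbb{R}^l$. Every connected covering space $X$ of $M$ therefore admits a proper map to an $l$-dimensional flat orbifold, with fibers of diameter at most that of $M_0$. It follows that
\[\dimmc(X \times \mathbb{R}^{n'-n}) \leq l+n'-n.\]
Since $M$ is large in codimension two, we obtain $l \geq n-2$. As $R$ is a positive constant, $M_0$ is a round two-sphere.

Conversely, if $\tilde M$ is the product of $\mathbb{R}^{n-2}$ with a round two-sphere of radius $r$, then $\mathscr{A}(M,g)=4\pi r^2$ and $R=2/r^2$, so equality holds in \eqref{bound}. Theorem \ref{main} is proved.

\end{document}
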